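\documentclass[a4paper, reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\mK}{\mathcal K}
\newcommand{\mF}{\mathcal F}
\newcommand{\mE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\numberwithin{equation}{section}

\begin{document}

\title[Almost optimal dimension-free maximal bounds]{Almost optimal
dimension-free bounds for maximal functions, with and without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a probability density on $\R^d$ which is a non-increasing function of each $|x_i|$. No convexity is assumed. We prove that the maximal operator of the dilates of $K$ has norm at most
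\[
Cp'\log(ep'),\qquad p'=\frac p{p-1},
\]
on $L^p(\R^d)$ for every $p>1$, where $C$ is universal. The same bound holds for simplices, and for all convex bodies invariant under a finite reflection group which fixes only the origin. For each convex body in these classes, including cubes and $\ell^q$ balls, the norm is at least $cp'$, so the bound is optimal up to the logarithm. The bound known for general convex bodies is $\exp(Cp')$. We also obtain a dimension-free inequality on $L\log L\log\log L$. The proof rests on a one-sided entropy inequality for the derivative of the averages with respect to the radius.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main results}
Given a probability density $K$ on $\R^d$, put
\[
\mK_tf(x)=\int_{\R^d}f(x+ty)K(y)\dd y,\qquad
\mK_*f(x)=\sup_{t>0}\mK_t|f|(x).
\]
Operator norms on $L^p(\R^d)$ are written $\|\cdot\|_{L^p(\R^d)}$, and $p'=p/(p-1)$. When $K=\one_G/|G|$, the operator $\mK_*$ is the Hardy--Littlewood maximal operator of the set $G$.

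For Euclidean balls the norm of $\mK_*$ tends to Doob's constant $p'$ as $d\to\infty$, by \cite{CW1,CHMNW}. We show that $p'$ gives the size of the norm, up to a logarithm and in every dimension, for a much larger family of kernels. Let $\mathfrak K_d$ be the class of probability densities on $\R^d$ of one of the following two kinds.
\begin{itemize}
\item[(S)] $K$ is \emph{solid}: $K(x)\ge K(y)$ whenever $|x_i|\le|y_i|$ for all $i$.
\item[(R)] $K=\one_G/|G|$, where $G$ is a convex body invariant under a finite group which is generated by orthogonal reflections and fixes no nonzero vector.
\end{itemize}
Class (S) contains the normalized indicators of all unconditional convex bodies. It also contains those of many sets far from convex, such as $\ell^q$ balls with $0<q<1$, hyperbolic crosses, and arbitrary finite unions of centered boxes with sides parallel to the axes. Up to a linear map, class (R) contains every simplex with barycenter at the origin.

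\begin{thm}\label{thm:main}
There is a universal constant $C$ such that for all $d\ge1$, $K\in\mathfrak K_d$ and $p\in(1,\infty)$,
\[
\|\mK_*\|_{L^p(\R^d)}\le Cp'\log(ep').
\]
\end{thm}

This follows from an endpoint estimate. For $s\ge1$ let $L(s)=\log(es)\log(e\log(es))$.

\begin{thm}\label{thm:end}
There is a universal constant $C$ such that for all $d\ge1$, $K\in\mathfrak K_d$, $\lambda>0$ and measurable $f$,
\begin{equation}\label{eq:end}
\int_{\R^d}(\mK_*f-C\lambda)_+\dd x\le C\int_{\{|f|>\lambda\}}|f|\,L\Big(\frac{|f|}\lambda\Big)\dd x .
\end{equation}
\end{thm}

For convex bodies, Theorem \ref{thm:main} determines the exponent of growth as $p\to1$, uniformly in the body and the dimension.

\begin{corollary}\label{cor}
Let $K=\one_G/|G|$, where $G$ is an unconditional convex body or, more generally, a body as in \textup{(R)}. Then, with universal constants $c,C>0$,
\[
cp'\le\|\mK_*\|_{L^p(\R^d)}\le Cp'\log(ep'),\qquad 1<p<\infty.
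\]
\end{corollary}

The method also shows that the averages are Lipschitz functions of the logarithm of the radius.

\begin{thm}\label{thm:lip}
There is a universal constant $C$ such that for $K\in\mathfrak K_d$, $p\in(1,\infty)$ and $s,t>0$,
\[
\|\mK_t-\mK_s\|_{L^p(\R^d)}\le C\max\{p,p'\}\,|\log(t/s)|.
\]
\end{thm}

Our main tool is a general principle concerning a single scale. Let $1\le n\le d$ and $\kappa\in\{0,4\}$. We call a bounded random vector $V\in(0,\infty)^n$ \emph{$\kappa$-admissible} if, for each $i$, the conditional density of $V_i$ given $V_{-i}=(V_j)_{j\ne i}$ is
\[
(\kappa+1)\,b_i^{-\kappa-1}v^\kappa\,\one_{(0,b_i)}(v)\qquad\text{for some } b_i=b_i(V_{-i})>0.
\]
Let $\eps_1,\dots,\eps_n$ be independent uniform signs, independent of $V$, and write $\eps V=\sum_{i\le n}\eps_iV_ie_i$. Define
\[
C^i_rF(x)=\tfrac12\big(F(x+re_i)+F(x-re_i)\big),\qquad C_V=C^1_{V_1}\cdots C^n_{V_n},
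\]
\[
AF(x)=\E F(x+\eps V),\qquad TF(x)=\frac{\mathrm d}{\mathrm dt}\Big|_{t=1}\E F(x+t\eps V).
\]
For $H\ge1$, let $\mF_H$ be the set of functions $F$ such that $F-1$ is a Schwartz function and $1\le F\le e^H$. For such $F$ put
\[
\Ent F=\int_{\R^d}F\log F\dd x,\qquad D(F)=\Ent F-\E\Ent(C_VF).
\]

\begin{thm}\label{thm:principle}
Let $V$ be $\kappa$-admissible and $F\in\mF_H$. Then, with a universal constant $C$,
\begin{align}
\int_{\R^d}(|TF|-AF)_+\dd x&\le C\,D(F),\label{eq:two}\\
\int_{\R^d}(-TF-R\,AF)_+\dd x&\le C\Big(\frac HR\Big)^{1/21}D(F),\qquad R\ge H.\label{eq:one}
\end{align}
\end{thm}

The sign in \eqref{eq:one} matters. As the radius grows, an average can jump up when new mass enters the set. Inequality \eqref{eq:one} says that it rarely falls at a relative rate much larger than $H$. Thus $H$ takes the place of $d$ in the trivial bound $-t\partial_t\mK_tf\le d\,\mK_tf$, valid for $f\ge0$.

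\subsection{Historical background}
Dimension-free $L^p$ bounds for Euclidean balls are due to Stein, see \cite{SS}. For symmetric convex bodies they were obtained by Bourgain \cite{B1} when $p\ge2$, and by Bourgain \cite{B2} and Carbery \cite{Ca} when $p>3/2$. M\"uller \cite{Mu} reached all $p>1$ for $\ell^q$ balls with fixed $1\le q<\infty$, and Bourgain \cite{B3} did so for cubes. These results are surveyed in \cite{DGM}. Very recently the full range $p>1$ was obtained for unconditional convex bodies in \cite{U}, and for all convex bodies with barycenter at the origin by Wang \cite{W}. Our lower bound aside, the convex case of Theorem \ref{thm:main} is therefore new only in its dependence on $p$. We know of no earlier dimension-free theorem for general solid sets.

The size of the constant is well understood for radial kernels. Ciccone and Wr\'obel \cite{CW1} showed that the norms for Gaussians, balls and spheres have a common limit as $d\to\infty$, lying between $\frac25p'$ and $p'$. In \cite{CW2} they showed that balls are asymptotically minimal among symmetric convex bodies. Ciccone, Hormozi, Madrid, Niksi\'nski and Wr\'obel \cite{CHMNW} identified the limit as $p'$. For the centered operator on the line the norm equals $p'$, see \cite{Ma,CHMNW}.

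Far less is known about the constant for other bodies. As noted in \cite{CW2}, the proof in \cite{B3} yields essentially no estimate for cubes. Wang's theorem gives
\begin{equation}\label{eq:wang}
\|\mK_*\|_{L^p(\R^d)}\le\exp(Cp').
\end{equation}
Such growth is too fast to give, by extrapolation, an inequality on any class $L(\log L)^k$. At $p=1$, Aldaz \cite{Al} proved that the weak type constants for cubes are unbounded, and Iakovlev and Str\"omberg \cite{IS} showed that they grow at least like $d^{1/4}$. Theorem \ref{thm:end} is a dimension-free substitute for this failed endpoint.

Estimates for fractional derivatives of $t\mapsto\mK_t$ of order less than one underlie the arguments in \cite{Ca,Mu,B3}. Theorem \ref{thm:lip} controls the full derivative.

\subsection{Structure of the paper and our methods}
Section \ref{sec:principle} proves Theorem \ref{thm:principle}. We treat the coordinates one at a time, as in Lindeberg's method. The earlier sign averages act on $F$ and the later ones act on a test function. The resulting terms are controlled by two telescoping sums, one of entropies and one of variances. This does not require the $V_i$ to be independent. The gain in \eqref{eq:one} comes from the classical energy estimate for increasing processes, applied to the reversed walk.

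Section \ref{sec:aux} collects facts about Fisher information. In Section \ref{sec:smooth} we smooth the kernel by a Gaussian whose widths are random and follow the sizes of the coordinates. To estimate the smoothing error we integrate by parts against a score whose covariance is of order $1/h$ at width $h$. An estimate of this kind is also the key step in Wang's proof \cite{W}. In our setting, sign symmetry makes it elementary.

Section \ref{sec:main} removes the smoothing by a one-sided chaining argument and concludes by the method of rotations and Yano's extrapolation. Section \ref{sec:final} contains the lower bounds.

\subsection{Notation}
\begin{enumerate}
\item We write $X\lesssim Y$ when $X\le CY$ with a universal constant $C$.
\item Integrals without a domain or a variable are over $\R^d$ with respect to Lebesgue measure, and $\langle f,g\rangle=\int fg$. Also $y_+=\max\{y,0\}$.
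\item $Z$ is a standard Gaussian vector in $\R^d$, independent of everything else. For $\rho\in(0,\infty)^d$ we write $\rho Z=(\rho_iZ_i)_i$ and $P^\rho_rf(x)=\E f(x+r\rho Z)$, the expectation being in $Z$ only.
\item $J_i(F)=\int(\partial_iF)^2/F$.
\end{enumerate}

\section{Proof of Theorem \ref{thm:principle}}\label{sec:principle}

Fix a measurable, compactly supported function $w\colon\R^d\to[0,1]$. Put $D=D(F)$ and $N=\langle w,AF\rangle$. We shall prove that
\begin{align}
|\langle w,TF\rangle|&\lesssim\sqrt{DN}+D,\label{eq:twow}\\
-\langle w,TF\rangle&\le C\big(\eta^{-5}\sqrt{HDN}+\sqrt\eta\,D\big),\qquad0<\eta\le1.\label{eq:onew}
\end{align}
By the inequality of arithmetic and geometric means, the first estimate gives $|\langle w,TF\rangle|\le N+CD$. The second gives
\[
-\langle w,TF\rangle\le RN+C\big(\eta^{-10}H/R+\sqrt\eta\big)D,
\]
and we choose $\eta=(H/R)^{2/21}$. The supremum over $w$ then yields \eqref{eq:two} and \eqref{eq:one}.

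\subsection{Two telescoping sums}
For $0\le i\le n$ let
\[
F_i=C^1_{V_1}\cdots C^i_{V_i}F,\qquad w_i=C^{i+1}_{V_{i+1}}\cdots C^n_{V_n}w .
\]
Neither $F_{i-1}$ nor $w_i$ depends on $V_i$. When $i$ is fixed, we write $\E_i$ for the expectation given $V_{-i}$, abbreviate $x+re_i$ to $x+r$, and put
\[
\nu=F_{i-1},\qquad b=b_i,\qquad\Delta_rg(z)=g(z+r)-g(z-r),
\]
\[
\omega(r)=\int\big(\sqrt{\nu(x+r)}-\sqrt{\nu(x)}\big)^2\dd x,\qquad
\Omega_i=\sup_{|r|\le3b}\omega(r).
\]

The function $\varphi(\tau)=\frac{1+\tau}2\log(1+\tau)+\frac{1-\tau}2\log(1-\tau)$ satisfies $\tau^2/2\le\varphi(\tau)\le\tau^2$ on $[-1,1]$. If $y,y'>0$ and $m=(y+y')/2$, then
\[
\tfrac12(y\log y+y'\log y')-m\log m=m\,\varphi\Big(\frac{y-y'}{y+y'}\Big).
\]
This lies between $\frac14(\sqrt y-\sqrt{y'})^2$ and $(\sqrt y-\sqrt{y'})^2$. Hence
\begin{equation}\label{eq:JS}
\tfrac14\omega(2v)\le\Ent\nu-\Ent(C^i_v\nu)\le\omega(2v).
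\end{equation}

The function $\sqrt\omega$ is even and subadditive. For $0\le r\le b/2$, averaging the inequality $\omega(r)\le2\omega(s)+2\omega(s+r)$ over $s\in[b,3b/2]$ gives
\[
\omega(r)\le\frac8b\int_b^{2b}\omega(s)\dd s\lesssim\E_i\,\omega(2V_i).
\]
Since $\omega(6r)\le36\,\omega(r)$, we get $\Omega_i\lesssim\E_i\,\omega(2V_i)$. By \eqref{eq:JS},
\begin{equation}\label{eq:sum1}
\sum_i\E\,\Omega_i\lesssim\sum_i\E(\Ent F_{i-1}-\Ent F_i)=D.
\end{equation}

Next, $\langle F_i,w_i^2\rangle-\langle F_{i-1},w_{i-1}^2\rangle=\frac14\int F_{i-1}(\Delta_{V_i}w_i)^2$. Therefore
\begin{equation}\label{eq:sum2}
\sum_i\E\int F_{i-1}(\Delta_{V_i}w_i)^2\le4\,\E\langle F_n,w^2\rangle\le4N.
\end{equation}

\subsection{Proof of \eqref{eq:twow}}
Put $\phi_i(v)=\langle w_i,C^i_v\nu\rangle$, so that $\langle w,TF\rangle=\sum_i\E[V_i\phi_i'(V_i)]$. Integration by parts gives
\[
\E_i[V_i\phi_i'(V_i)]=(\kappa+1)\big(\phi_i(b)-\E_i\phi_i(V_i)\big).
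\]
For $0<v<b$ define
\[
B=\min\{b,2v\},\qquad\alpha=\frac{B-v}2,\qquad\beta=\frac{B+v}2.
\]
Under an expectation these are evaluated at $v=V_i$. The event $\{V_i<b/2\}$ has conditional probability $2^{-\kappa-1}$, and on it $2V_i$ has the original conditional law of $V_i$. Thus
\begin{equation}\label{eq:B}
-\E_i[V_i\phi_i'(V_i)]=\frac{\kappa+1}{1-2^{-\kappa-1}}\,\E_i[\phi_i(V_i)-\phi_i(B)].
\end{equation}
Since $\beta-\alpha=v$ and $\beta+\alpha=B$, expanding the product shows that
\begin{equation}\label{eq:product}
\phi_i(v)-\phi_i(B)=\frac12\int\Delta_\alpha\nu(z)\,\Delta_\beta w_i(z)\dd z=X_i+X_i'.
\end{equation}
Here $X_i$ is the contribution of the set where $\max\{\nu(z+\alpha),\nu(z-\alpha)\}\le4\nu(z)$, and $X_i'$ is the contribution of its complement.

On the first set $|\Delta_\alpha\nu|\le4\sqrt\nu\,|\Delta_\alpha\sqrt\nu|$, so
\[
|X_i|\le2\,\Omega_i^{1/2}\Big(\int\nu\,(\Delta_\beta w_i)^2\Big)^{1/2}.
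\]
The map $v\mapsto\beta$ is an increasing bijection of $(0,b)$ with slope at least $1/2$, and $\beta\ge v$. The conditional density of $V_i$ is non-decreasing on $(0,b)$, so the conditional density of $\beta$ is at most twice that of $V_i$. By \eqref{eq:sum1}, \eqref{eq:sum2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:good}
\sum_i\E|X_i|\lesssim\sqrt{DN}.
\end{equation}

In $X_i'$ substitute $x=z+\sigma\alpha$, where $\sigma=\pm1$ selects the larger of $\nu(z\pm\alpha)$. With
\[
q(x,r)=\big(\nu(x)-\nu(x-2r)\big)_+\,\one_{\{\nu(x)>4\nu(x-r)\}}
\]
we obtain
\begin{equation}\label{eq:bad}
X_i'=\frac12\sum_{\sigma=\pm1}\int q(x,\sigma\alpha)\big(w_i(x+\sigma v)-w_i(x-\sigma B)\big)\dd x.
\end{equation}
Where $q(x,r)\ne0$ we have $q(x,r)\le\nu(x)\le4(\sqrt{\nu(x)}-\sqrt{\nu(x-r)})^2$. Hence $|X_i'|\le4\Omega_i$. Together with \eqref{eq:sum1} and \eqref{eq:good}, this proves \eqref{eq:twow}.

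\subsection{Proof of \eqref{eq:onew}}
Let $\chi_i(x,v)=1$ if
\[
\big|\{r\in[-2v,2v]:\ \nu(x+r)\le\nu(x)/2\}\big|>\eta v,
\]
and $\chi_i(x,v)=0$ otherwise. The function $\chi_i$ depends on $V$ only through $V_1,\dots,V_{i-1}$. In \eqref{eq:bad} we drop the negative term. We use $q\le\nu$ where $\chi_i=1$, and $w_i\le1$ elsewhere. At $v=V_i$ this gives
\begin{equation}\label{eq:split}
X_i'\le\int F_{i-1}(x)\chi_i(x,V_i)w_{i-1}(x)\dd x
+\frac12\sum_{\sigma=\pm1}\int q(x,\sigma\alpha)\big(1-\chi_i(x,V_i)\big)\dd x.
\end{equation}
We first show that the second term is small.

\begin{lemma}\label{lem:flat}
For $\sigma=\pm1$ we have $\E_i\int q(x,\sigma\alpha)(1-\chi_i(x,V_i))\dd x\lesssim\sqrt\eta\,\Omega_i$.
\end{lemma}

\begin{proof}
Let $\ell=2^{-k}b$ with $k\ge1$. On $(\ell,2\ell)$ the map $v\mapsto\alpha$ is affine with slope $\pm\frac12$, and $0\le\alpha\le\ell$. Fix a line parallel to $e_i$ and divide it into intervals $I$ of length $\ell$. Let $3I$ and $5I$ be the concentric dilates, let $c_I$ be the mean of $\sqrt\nu$ on $5I$, and put
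\[
O_I=\int_{5I}(\sqrt\nu-c_I)^2=\frac1{10\ell}\int_{5I}\int_{5I}\big(\sqrt{\nu(x)}-\sqrt{\nu(x')}\big)^2\dd x\dd x'.
\]

Let $\mathcal P$ be the set of pairs $(x,v)\in I\times(\ell,2\ell)$ with $\chi_i(x,v)=0$. We may assume it is nonempty. Put
\[
m=\sup_{(x,v)\in\mathcal P}\nu(x),\qquad E=\{z\in3I:\ \nu(z)<m/4\}.
\]
For each $(x,v)\in\mathcal P$ the interval $[x-2v,x+2v]$ contains $3I$. Letting $\nu(x)$ approach $m$, we find that $\{z\in3I:\nu(z)<m/2\}$ has measure at most $2\eta\ell$. In particular, $\nu\ge m/2$ on a subset of $3I$ of measure at least $\ell$. It follows that
\begin{equation}\label{eq:holes}
|E|\le2\eta\ell,\qquad m|E|\lesssim O_I.
\end{equation}

If $(x,v)\in\mathcal P$ and $q(x,\sigma\alpha)\ne0$, then $z=x-\sigma\alpha$ belongs to $E$ and
\[
q(x,\sigma\alpha)\le2\sqrt m\,|\Delta_\alpha\sqrt\nu(z)|.
\]
Therefore, using \eqref{eq:holes} in the last step,
\begin{align*}
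\iint_{\mathcal P}q(x,\sigma\alpha)\dd x\dd v
&\le4\sqrt m\int_E\int_0^\ell|\Delta_\alpha\sqrt\nu(z)|\dd\alpha\dd z
\le4\sqrt m\,|E|\int_{5I}|\sqrt\nu-c_I|\\
&\le4\sqrt{m|E|}\,\sqrt{|E|}\,\sqrt{5\ell\,O_I}\lesssim\sqrt\eta\,\ell\,O_I.
\end{align*}
The sum of $O_I$ over $I$, integrated over all the lines, is at most $\frac1{2\ell}\int_{-5\ell}^{5\ell}\omega(r)\dd r\le5\Omega_i$. The conditional density of $V_i$ is at most $5/b$, and the lengths $\ell$ sum to $b$. The lemma follows.
\end{proof}

For the first term in \eqref{eq:split}, consider the walk $Y_0=x$, $Y_i=Y_{i-1}+\eps_iV_ie_i$. Write $\mathbf E[\,\cdot\,]=\int F(x)\,\E[\,\cdot\,]\dd x$ and $\xi_i=\chi_i(Y_{i-1},V_i)$. Then
\begin{equation}\label{eq:walk}
\sum_i\E\int F_{i-1}\,\chi_i(\cdot,V_i)\,w_{i-1}
=\mathbf E\Big[w(Y_n)\sum_i\xi_i\Big]
\le N^{1/2}\Big(\mathbf E\Big(\sum_i\xi_i\Big)^2\Big)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:count}
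We have $\mathbf E(\sum_i\xi_i)^2\lesssim\eta^{-10}HD$.
\end{lemma}

\begin{proof}
Let $\gamma_i$ be the indicator of the event
\[
F_{i-1}(Y_{i-1}+2\eps_iV_ie_i)\le\tfrac12F_{i-1}(Y_{i-1}).
\]

\emph{Step 1: comparison of $\xi_i$ with $\gamma_i$.} Fix the starting point. Condition on $V_{-i}$ and $\eps_1,\dots,\eps_{i-1}$, and put $y=Y_{i-1}$. Then $\gamma_i=1$ exactly when $\eps_iV_i$ lies in
\[
\mathcal N=\{r\in[-b,b]:\ \nu(y+2r)\le\nu(y)/2\}.
\]
If $\chi_i(y,v)=1$ for some $v<b$, then $|\mathcal N|\ge\eta v/2$. On $[-b,b]$ the density of $\eps_iV_i$ is a non-decreasing function of the modulus. So, conditionally,
\[
\Prob(\gamma_i=1)\ge\Prob(V_i\le\eta v/4)\ge(\eta/4)^5\,\Prob(V_i\le v).
\]
The supremum over such $v$ gives $\Prob(\xi_i=1)\le\Lambda\,\Prob(\gamma_i=1)$, where $\Lambda=(4/\eta)^5$.

Both $\xi_i$ and $\gamma_i$ are measurable with respect to $\mathcal G_i=\sigma(\eps_j,V_j:j\le i)$. Let a bar denote the conditional expectation given $\mathcal G_{i-1}$. We have shown that $\bar\xi_i\le\Lambda\bar\gamma_i$. Moreover,
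\[
\Big\|\sum_i\bar\gamma_i\Big\|_2^2
\le2\,\E\sum_i\bar\gamma_i\sum_{j\le i}\bar\gamma_j
=2\,\E\sum_i\gamma_i\sum_{j\le i}\bar\gamma_j
\le2\Big\|\sum_i\gamma_i\Big\|_2\Big\|\sum_i\bar\gamma_i\Big\|_2 .
\]
By orthogonality, and because $\sum_i\gamma_i$ is an integer,
\[
\Big\|\sum_i(\xi_i-\bar\xi_i)\Big\|_2^2\le\E\sum_i\xi_i\le\Lambda\,\E\sum_i\gamma_i\le\Lambda\Big\|\sum_i\gamma_i\Big\|_2^2 .
\]
Thus $\|\sum_i\xi_i\|_2\le3\Lambda\|\sum_i\gamma_i\|_2$ for every starting point. It remains to show that
\begin{equation}\label{eq:gamma}
\mathbf E\Big(\sum_i\gamma_i\Big)^2\lesssim HD.
\end{equation}

\emph{Step 2: reversing the walk.} Fix $V$. Under $F(x)\dd x$ and the uniform signs, the endpoint $Y_n$ has distribution $F_n(y)\dd y$. Given $Y_n=y$, the sequence $Y_n,\dots,Y_0$ is a Markov chain. It moves from $Y_i$ to $Y_i\pm V_ie_i$ with probability
\[
\pi_i^\pm=\frac{F_{i-1}(Y_i\pm V_ie_i)}{2F_i(Y_i)}.
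\]
Indeed, the product of these probabilities along a path is $2^{-n}F(Y_0)/F_n(y)$. Write $\E^y$ for the expectation of this chain, and put
\[
\delta_i=\E^y\big[\log F_{i-1}(Y_{i-1})-\log F_i(Y_i)\,\big|\,Y_i\big]=\varphi(\pi_i^+-\pi_i^-).
\]
Let $\zeta_i$ be the indicator of $|\pi_i^+-\pi_i^-|\ge1/3$. It is a function of $Y_i$, and $\gamma_i\le\zeta_i\le18\,\delta_i$. Since $1\le F_j\le e^H$ for all $j$, telescoping gives $\E^y[\sum_{j\le i}\delta_j\,|\,Y_i]\le H$. Consequently
\[
\E^y\Big(\sum_i\zeta_i\Big)^2\le2\sum_i\E^y\Big[\zeta_i\sum_{j\le i}\zeta_j\Big]
\le36H\sum_i\E^y\zeta_i\lesssim H\sum_i\E^y\delta_i .
\]
The integral of the last sum against $F_n(y)\dd y$ is $\Ent F-\Ent F_n$. Averaging over $V$ proves \eqref{eq:gamma}.
\end{proof}

By \eqref{eq:split}, \eqref{eq:walk}, \eqref{eq:sum1} and the two lemmas,
\[
\sum_i\E X_i'\le C\big(\eta^{-5}\sqrt{HDN}+\sqrt\eta\,D\big).
\]
With \eqref{eq:B}, \eqref{eq:product} and \eqref{eq:good}, this gives \eqref{eq:onew}. Theorem \ref{thm:principle} is proved. \qed

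\section{Auxiliary lemmas for Fisher information}\label{sec:aux}

By convexity, neither $\Ent$ nor $J_i$ increases when a function is replaced by an average of its translates. We use this fact without further comment.

\begin{lemma}\label{lem:entropy}
Let $f\in\mF_H$ and $\rho\in(0,\infty)^d$. Then
\begin{equation}\label{eq:debruijn}
\int_0^\infty\sum_ir^2\rho_i^2J_i(P^\rho_rf)\frac{\mathrm dr}r\le\Ent f.
\end{equation}
Suppose in addition that $V$ is admissible and $\E V_i^2\le\rho_i^2$ for $i\le n$. Let $D_t$ be the functional $D$ associated with $tV$. Then for $0<h\le1$,
\begin{equation}\label{eq:window}
\int_0^\infty D_t(P^\rho_{th}f)\frac{\mathrm dt}t\le\log(e/h)\Ent f.
\end{equation}
\end{lemma}

\begin{proof}
Put $\mE(r)=\Ent(P^\rho_rf)$, so that $0\le\mE\le\Ent f$. Since $\partial_rP^\rho_rf=r\sum_i\rho_i^2\partial_i^2P^\rho_rf$, integration by parts gives de Bruijn's identity
\[
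-r\mE'(r)=\sum_ir^2\rho_i^2J_i(P^\rho_rf).
\]
This implies \eqref{eq:debruijn}.

In \eqref{eq:JS} we have $\omega(2v)\le4v^2\int(\partial_i\sqrt\nu)^2=v^2J_i(\nu)$. By telescoping, every $F\in\mF_H$ satisfies
\[
\Ent F-\Ent(C_{tV}F)\le t^2\sum_iV_i^2J_i(F).
\]
Apply this to $F=P^\rho_tf$ and use $\Ent(C_{tV}P^\rho_{th}f)\ge\Ent(C_{tV}P^\rho_tf)$. We get
\[
D_t(P^\rho_{th}f)\le\mE(th)-\mE(t)-t\mE'(t).
\]
Integration against $\mathrm dt/t$ gives \eqref{eq:window}.
\end{proof}

\begin{lemma}\label{lem:fisher}
Let $\kappa\in\{0,4\}$ and $k(u)=\frac{\kappa+1}{2b}|u/b|^\kappa\one_{(-b,b)}(u)$. Let $g_\tau$ be the centered Gaussian density on $\R$ with variance $\tau^2$. Then
\[
\int_\R\frac{((k*g_\tau)')^2}{k*g_\tau}\lesssim\frac1{b\tau}.
\]
\end{lemma}

\begin{proof}
By scaling, let $b=1$. The integral is at most $\int_\R(g_\tau')^2/g_\tau=\tau^{-2}$, so we may assume $\tau\le1$. The distributional derivative of $k$ is $\kappa k(u)/u$ plus two point masses of bounded size at $\pm1$.

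By the Cauchy--Schwarz inequality, the first part contributes at most a constant times $\int_\R(\kappa/u)^2k(u)\dd u\lesssim1$. For the point mass at $1$, note that
\[
k*g_\tau(y)\gtrsim\int_{1-\tau/2}^1g_\tau(y-u)\dd u\gtrsim\tau\,g_\tau(y-1)\,e^{-|y-1|/\tau}.
\]
Its contribution is therefore at most a constant times
\[
\tau^{-1}\int_\R g_\tau(y)e^{|y|/\tau}\dd y\lesssim\tau^{-1}.
\]
The point $-1$ is symmetric.
\end{proof}

\section{Estimates for the smoothed averages}\label{sec:smooth}

\subsection{Reductions}\label{sec:red}
In case (S), it suffices to prove Theorems \ref{thm:end} and \ref{thm:lip} when $K=\one_G/|G|$ and $G$ is a finite union of open boxes $\prod_i(-r_i,r_i)$. Indeed, $K$ is an average of the normalized indicators of its superlevel sets, and both statements are preserved by averaging the kernel. If $G$ is such a superlevel set, then the boxes with rational $r_i$ contained in $G$ cover $sG$, up to a null set, for every $s<1$. So they cover almost all of $G$. Along an increasing sequence of finite unions, \eqref{eq:end} passes to the limit by Fatou's lemma. Theorem \ref{thm:lip} passes to the limit because the kernels converge in $L^1$.

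Let $U$ be uniform on $G$ and put $V_i=|U_i|$. Then $U=\eps V$, where the signs are independent and uniform. Given $V_{-i}$, the variable $V_i$ is uniform on an interval $(0,a_i)$. So $V$ is $0$-admissible. Take independent variables $S_1,\dots,S_d$ with density $4s^3$ on $(0,1)$, independent of $U$, and put
\[
\rho_i=V_i/S_i.
\]
The joint density of $(V,\rho)$ is proportional to $\one_G(v)\prod_jv_j^4\rho_j^{-5}\one_{\{0<v_j<\rho_j\}}$. Hence
\begin{equation}\label{eq:cond}
\text{given $\rho$, the vector $V$ is $4$-admissible, with }b_i=\min\{a_i,\rho_i\}.
\end{equation}

In case (R), again let $U$ be uniform on $G$. Its mean is zero and its covariance matrix commutes with the group. After a linear change of variables which preserves the invariance, the covariance is the identity. We put $\rho=(1,\dots,1)$. There is a random orthonormal set $\Theta$ of normals to reflecting hyperplanes, independent of $U$, such that
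\begin{equation}\label{eq:Theta}
\E\sum_{\theta\in\Theta}\theta\otimes\theta=\tfrac12\,\mathrm{Id}.
\end{equation}
To see this, recall that the group is a product of irreducible reflection groups acting on mutually orthogonal subspaces, and that the Coxeter graph of each factor is a tree \cite[Chapter 2]{Hu}. A tree is bipartite, so in each factor we can choose at least half of the simple roots to be mutually orthogonal. Apply a uniformly random group element to them. By Schur's lemma, the expected projection onto their span is $c$ times the identity of that subspace, with $c\ge\frac12$. Keeping these roots with probability $1/(2c)$ gives \eqref{eq:Theta}.

Once $\Theta$ is fixed, we use orthonormal coordinates in which $\Theta=\{e_1,\dots,e_n\}$. Given $U_{n+1},\dots,U_d$, the vector $(U_1,\dots,U_n)$ is uniform on an unconditional convex body. So it has the form $\eps V$ with $V$ being $0$-admissible. If $\Theta$ is empty, the corresponding operator $T$ is zero.

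\subsection{The two estimates}
In both cases, for $f\in\mF_H$, $s\in\R$ and $0\le h\le1$, define
\[
u^h(s,x)=\E f\big(x+e^s(U+h\rho Z)\big).
\]
Thus $u^0(s,\cdot)=\mK_{e^s}f$. Since $\E|\rho|^3<\infty$, the differentiations under the expectation below are justified.

\begin{proposition}\label{prop:smooth}
For $0<h\le1$ and $R\ge1$,
\begin{align}
\int_\R\int\frac{(h\partial_hu^h)^2}{u^h}\dd x\dd s&\lesssim h\Ent f,\label{eq:h}\\
\int_\R\int(-\partial_su^h-3Ru^h)_+\dd x\dd s&\lesssim\Big(\min\Big\{1,\frac HR\Big\}^{1/21}\log\frac eh+h\Big)\Ent f.\label{eq:s}
\end{align}
\end{proposition}

\begin{proof}[Proof in case \textup{(S)}]
Write $t=e^s$ and put
\[
\tau_i=th\rho_i/\sqrt2,\qquad F=P^\rho_{th/\sqrt2}f,\qquad W=tU+\tau Z.
\]
Splitting the Gaussian into two equal parts gives
\[
u^h=\E F(x+W),\qquad h\partial_hu^h=2\,\E\sum_i\tau_i^2\,\partial_i^2F(x+W).
\]
By \eqref{eq:cond}, the conditional density $k_i$ of $W_i$ given $(\rho,U_{-i},Z_{-i})$ is the one in Lemma \ref{lem:fisher}, with parameters $tb_i$ and $\tau_i$. Put $\psi_i=-k_i'(W_i)/k_i(W_i)$. Integration by parts in $W_i$ gives
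\[
h\partial_hu^h=2\,\E\sum_i\tau_i^2\psi_i\,\partial_iF(x+W).
\]
By the Cauchy--Schwarz inequality and translation invariance,
\[
\int\frac{(h\partial_hu^h)^2}{u^h}\dd x\le4\,\E\sum_{i,j}\tau_i^2\tau_j^2\psi_i\psi_j\int\frac{\partial_iF\,\partial_jF}F .
\]
Reversing the signs of $\eps_i$ and $Z_i$ reverses $\psi_i$. It leaves $\rho$, $F$ and all other $\psi_j$ unchanged. So the terms with $i\ne j$ vanish, and Lemma \ref{lem:fisher} yields
\begin{equation}\label{eq:diag}
\int\frac{(h\partial_hu^h)^2}{u^h}\dd x\lesssim h\sum_i\E\Big[\frac{\rho_i}{b_i}\,\tau_i^2J_i(F)\Big].
\end{equation}

To remove the factor $\rho_i/b_i$, condition on $(V_{-i},\rho_{-i})$. Then $Y=\rho_i/a_i$ is a uniform variable on $(0,1)$ divided by $S_i$. It has a fixed law with $\E Y^3=1$. Also $\rho_i/b_i=\max\{1,Y\}$, and $J_i(F)=j(Y)$ for a non-increasing function $j$. Therefore
\[
\E\big[Y^3j(Y)\one_{\{Y>1\}}\big]\le j(1)\lesssim\E\big[Y^2j(Y)\one_{\{Y\le1\}}\big].
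\]
It follows that the right side of \eqref{eq:diag} is at most $Ch\,\E\sum_i\tau_i^2J_i(F)$. Integrating in $s$ and applying \eqref{eq:debruijn} for each $\rho$ proves \eqref{eq:h}.

Now let $A_t$ and $T_t$ be the operators associated with the conditional law of $tV$ given $\rho$. Then
\[
u^h=\E\,A_tP^\rho_{th}f,\qquad\partial_su^h=\E\,T_tP^\rho_{th}f+h\partial_hu^h.
\]
Since $(|y|-u)_+\le y^2/u$ for $u>0$, we get
\[
(-\partial_su^h-3Ru^h)_+\le\E\big(-T_tP^\rho_{th}f-R\,A_tP^\rho_{th}f\big)_++\frac{(h\partial_hu^h)^2}{u^h}.
\]
We apply Theorem \ref{thm:principle} to the first term, using \eqref{eq:two} if $R<H$ and \eqref{eq:one} otherwise. As $V_i\le\rho_i$, we may then use \eqref{eq:window}. Together with \eqref{eq:h}, this proves \eqref{eq:s}.
\end{proof}

\begin{proof}[Proof in case \textup{(R)}]
By \eqref{eq:Theta}, the Laplacian equals $2\,\E\sum_{\theta\in\Theta}\partial_\theta^2$. We apply Jensen's inequality in $\Theta$, and for fixed $\Theta$ repeat the proof of \eqref{eq:diag} with $\kappa=0$ and the sum restricted to $i\le n$. Here $F$ and $\tau_i$ are deterministic. Moreover, $\E[1/(2b_i)]$ is the density of $U_i$ at zero. This is bounded by a universal constant, since the density of $U_i$ is even, log-concave and of variance one. So \eqref{eq:h} again follows from \eqref{eq:debruijn}.

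Let $A_t$ and $T_t$ be associated with the conditional law of $tV$ given $\Theta$ and $U^\perp=\sum_{i>n}U_ie_i$. By \eqref{eq:Theta},
\[
u^h=\E\,(A_tP^\rho_{th}f)(x+tU^\perp),\qquad
\partial_su^h=2\,\E\,(T_tP^\rho_{th}f)(x+tU^\perp)+h\partial_hu^h.
\]
We apply Theorem \ref{thm:principle} conditionally. The proof of \eqref{eq:window} uses only the second moments of $V$. So it applies to the average of $D_t$ over $U^\perp$, because $\E U_i^2=1$. This gives \eqref{eq:s}.
\end{proof}

\section{Proofs of the main results - Theorems \ref{thm:main}, \ref{thm:end} and \ref{thm:lip}}\label{sec:main}

We keep the reductions of Section \ref{sec:red}.

\begin{proposition}\label{prop:bounded}
There is a universal constant $C_0$ such that, if $H\ge1$, $g\in L^1(\R^d)$ and $0\le g\le e^H-1$, then
\[
\int(\mK_*g-C_0)_+\lesssim H\log(eH)\int g.
\]
\end{proposition}

\begin{proof}
The kernel is bounded, so convergence in $L^1$ implies pointwise convergence of each average. By Fatou's lemma we may assume $g\in C_c^\infty$. Then $f=1+g\in\mF_H$ and $\Ent f\le(H+1)\int g$. Put
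\[
\mathfrak E_{h,R}(x)=\int_\R(-\partial_su^h-3Ru^h)_+(s,x)\dd s.
\]
Integrating the derivative of $e^{3Rs}u^h$ shows that $u^h(s)\le e^{3R(s'-s)}(u^h(s')+\mathfrak E_{h,R})$ for $s\le s'$. Thus, for every $\delta>0$,
\begin{equation}\label{eq:gron}
u^h(s)\le e^{3R\delta}\Big(\frac1\delta\int_s^{s+\delta}u^h(s')\dd s'+\mathfrak E_{h,R}\Big).
\end{equation}

For $j\ge0$ set
\[
h_j=\frac{16^{-j}}H,\qquad M_j=\sup_{s\in\R}u^{h_j}(s),\qquad
Q_j=\int_\R\Big(\sqrt{u^{h_{j+1}}}-\sqrt{u^{h_j}}\Big)^2\dd s.
\]
By \eqref{eq:h}, $\|\partial_h\sqrt{u^h}\|_{L^2(\mathrm ds\,\mathrm dx)}\lesssim(h^{-1}\Ent f)^{1/2}$. Minkowski's inequality gives $\int Q_j\lesssim h_j\Ent f$.

Use \eqref{eq:gron} with $h=h_{j+1}$, $R=2^jH$ and $\delta=4^{-j}/H$. Inside the integral use
\[
y\le(1+2^{-j})y'+2^{j+1}(\sqrt y-\sqrt{y'})^2,\qquad y,y'\ge0.
\]
We obtain
\[
M_{j+1}\le\exp(4\cdot2^{-j})\,(M_j+E_j),\qquad E_j=2\cdot8^jH\,Q_j+\mathfrak E_{h_{j+1},2^jH}.
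\]
By \eqref{eq:s},
\[
\int E_j\lesssim\big(2^{-j}+2^{-j/21}(j+1+\log H)\big)\Ent f.
\]
Since $u^{h_j}\to u^0$ pointwise, iteration gives
\begin{equation}\label{eq:iter}
\mK_*f\le e^8\Big(M_0+\sum_{j\ge0}E_j\Big),\qquad\int\sum_{j\ge0}E_j\lesssim\log(eH)\Ent f.
\end{equation}

It remains to bound $M_0$. For $y\in\R^d$ let $\mathcal M_yg(x)=\sup_{t>0}\frac1t\int_0^tg(x+ry)\dd r$, and put $W=U+h_0\rho Z$. Inequality \eqref{eq:gron} with $R=\delta=1$ gives
\[
M_0\le e^3\big(1+e\,\E\,\mathcal M_Wg+\mathfrak E_{h_0,1}\big)
\le e^3\big(1+e+e\,\E(\mathcal M_Wg-1)_++\mathfrak E_{h_0,1}\big).
\]
By \eqref{eq:s}, $\int\mathfrak E_{h_0,1}\lesssim\log(eH)\Ent f$. The one-dimensional weak type inequality, applied on lines parallel to $y$, gives
\[
\int(\mathcal M_yg-1)_+=\int_1^{e^H}|\{\mathcal M_yg>\lambda\}|\dd\lambda\le H\int g.
\]
Together with \eqref{eq:iter}, this proves the proposition with $C_0=e^{11}(1+e)$.
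\end{proof}

\subsection{Proof of Theorem \ref{thm:end}}
We may assume that $f\ge0$, that $\lambda=1$, and that the right side of \eqref{eq:end} is finite. For $k\ge0$ put $g_k=2^kf\one_{\{e^k<f\le e^{k+1}\}}$. Then $f\le1+\sum_k2^{-k}g_k$, so
\[
(\mK_*f-1-2C_0)_+\le\sum_{k\ge0}2^{-k}(\mK_*g_k-C_0)_+.
\]
Apply Proposition \ref{prop:bounded} to $g_k$ with $H=2k+2$. Where $g_k\ne0$ we have $H\log(eH)\lesssim L(f)$. Summing over $k$ proves \eqref{eq:end}. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Let $1<p\le2$. Multiply \eqref{eq:end} by $\lambda^{p-2}$ and integrate over $\lambda>0$. This gives
\[
\frac{C^{1-p}}{p(p-1)}\|\mK_*f\|_p^p\le C\|f\|_p^p\int_0^\infty e^{-(p-1)r}L(e^r)\dd r
\lesssim\frac{\log(ep')}{(p-1)^2}\|f\|_p^p.
\]
Thus $\|\mK_*f\|_p^p\lesssim p'\log(ep')\|f\|_p^p$, which implies the claim. For $p>2$, use the case $p=2$ and the inequality $(\mK_*f)^{p/2}\le\mK_*(|f|^{p/2})$. \qed

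\subsection{Proof of Theorem \ref{thm:lip}}
In case (S), $t\partial_t\mK_t$ is the operator $T$ of a $0$-admissible vector. In case (R), by \eqref{eq:Theta}, it is twice an average of translates of such operators. So it suffices to prove that $\|T\|_{L^p(\R^d)}\lesssim\max\{p,p'\}$ when $\kappa=0$.

Integration by parts in $V_i$ shows that $T$ is convolution with an even finite signed measure. Its multiplier on $e^{\mathrm ix\cdot\xi}$ is
\[
\sum_i\E\Big[\Big(\cos(b_i\xi_i)-\frac{\sin(b_i\xi_i)}{b_i\xi_i}\Big)\prod_{j\ne i}\cos(V_j\xi_j)\Big].
\]
Put $c_j=|\cos(V_j\xi_j)|$. The first factor has modulus at most $C\min\{1,b_i^2\xi_i^2\}\lesssim\E_i(1-c_i)$. Since $\sum_i(1-c_i)\prod_{j\ne i}c_j\le1$, we get $\|T\|_{L^2(\R^d)}\lesssim1$.

Let $f\ge0$ be bounded and compactly supported, and write $f=\min\{f,\lambda\}+(f-\lambda)_+$. By mollification, \eqref{eq:two} with $D(F)$ replaced by the larger quantity $\Ent F$ holds for $F=1+(f-\lambda)_+/\lambda$. For $\min\{f,\lambda\}$ we use the $L^2$ bound. With $\Psi=(|Tf|-Af)_+$, we obtain
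\[
\int(\Psi-2\lambda)_+\lesssim\int_{\{f>\lambda\}}f\log\frac f\lambda+\frac1\lambda\int\min\{f,\lambda\}^2.
\]
For $1<p\le3/2$, integration against $\lambda^{p-2}\dd\lambda$ gives $\|\Psi\|_p^p\lesssim p'\|f\|_p^p$. Since $A$ is a contraction, $\|T\|_{L^p(\R^d)}\lesssim p'$ in this range. Duality and interpolation give the remaining exponents. \qed

\section{Concluding remarks - lower bounds}\label{sec:final}

Let $k$ be the first marginal of a compactly supported density $K$. Testing on $f(x_1)\one_{[-N,N]^{d-1}}$ and letting $N\to\infty$ shows that $\|\mK_*\|_{L^p(\R^d)}$ is at least the norm of the maximal operator of $k$ on the line.

\begin{proof}[Proof of Corollary \ref{cor}]
Only the lower bound remains. Take $e_1$ normal to a reflecting hyperplane. Then $k$ is even and log-concave, and after a dilation $k(0)=1$. If $k(1/8)<1/e$, log-concavity would give $\int_\R k\le\frac14(1+1/e)<1$. Hence $k\ge1/e$ on $[-\frac18,\frac18]$. So the maximal operator of $k$ is at least $\frac1{4e}$ times the centered Hardy--Littlewood operator on the line, whose norm is $p'$ by \cite{Ma,CHMNW}.
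\end{proof}

In (S), solid sets cannot be replaced by unconditional star-shaped sets. For $d\ge2$ consider the double cones $\{x:|x|\le1,\ |x_1|\ge(1-\delta)|x|\}$. As $\delta\to0$, their first marginals converge weakly to $\frac d2|r|^{d-1}\one_{[-1,1]}(r)$. For this kernel, the maximal function of $\one_{[0,1/d]}$ is at least $\frac12(1-e^{-1/2})$ on $[-1,-\frac12]$, as the choice $t=|x|+1/d$ shows. For small $\delta$ the norm is therefore at least $cd^{1/p}$.

Two questions are not settled here. We have not removed the factor $\log(ep')$ from Theorem \ref{thm:main}; it enters through \eqref{eq:window}. We also do not improve \eqref{eq:wang} for arbitrary convex bodies, since Theorem \ref{thm:principle} needs independent signs.

\end{document}
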